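# Random matrix statistics of the Sinai billiard in the small scatterer limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a flat torus with one hard disc of radius $R$ at wave number $k\to\infty$, with $\kappa=kR$ fixed. If the levels and directions of the empty torus are Poissonian, the local spectrum of the billiard converges to the zeros of a random KKR determinant containing all partial waves. We prove that these zeros converge to the bulk point process of the Gaussian orthogonal ensemble as $\kappa\to\infty$. In this double limit the Berry–Tabor conjecture therefore implies the Bohigas–Giannoni–Schmit conjecture for the Sinai billiard. For long rectangular tori we prove the Poisson hypothesis, and the result is unconditional. The billiard contains no disorder: only the energy is averaged.

## 1 Introduction

Quantum systems with chaotic classical dynamics are expected to have the level correlations of large random matrices. Bohigas, Giannoni and Schmit [1] based this conjecture on the Sinai billiard, which Berry had quantized by the KKR method [2].

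Dahlqvist and Vattay [3] approached the problem through discs that are small compared with the wavelength. They identified the diffractive periodic orbit determinant with the leading element of the KKR matrix. For its zeros they found numerically a transition from Poisson statistics to statistics close to, but different from, those of the Gaussian orthogonal ensemble (GOE). This one-channel problem is the Šeba billiard [4]. Bogomolny, Gerland and Schmit [5] computed its two-point function from a Poissonian empty spectrum, and rigorous spacing results for point scatterers include [6, 7].

GOE behaviour has been proved for systems with added disorder, such as smooth statistics of randomly perturbed chaotic Hamiltonians [8] and local statistics of Anderson models [9, 10]. We know of no such result for the billiard with one hard disc. Here we keep all partial waves and show that the transition of [3] ends exactly at the GOE.

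Take flat tori of area $\mathcal A$, with all periods at least one, and with Bloch boundary conditions. The torus may depend on $k$. Its plane waves have energies $E_j$ and directions $\theta_j$. Let $E$ be uniform in $[k^2,k^2+k^{3/2}]$. We use the following form of the Berry–Tabor conjecture [11].

> **(P)** As $k\to\infty$, the points $(\mathcal A(E_j-E)/4,\ \theta_j)$ converge in law to a Poisson process of intensity $dx\,d\theta/2\pi^2$.

A hypothesis of this kind underlies [12], and the pair correlation is known for Diophantine Bloch phases [13].

Remove a disc of radius $\kappa/k$, with Dirichlet conditions, and call the levels $\lambda_i$. Throughout, $\kappa$ is not a zero of any Bessel function $J_l$.

**Theorem 1.** *Under (P), the points $\mathcal A(\lambda_i-E)/4$ converge in law to a point process $\Xi_\kappa$ that depends only on $\kappa$. Hypothesis (P) holds for the tori $\mathbb R^2/(a\mathbb Z\times\mathbb Z)$, with fixed Bloch phases $2\pi\alpha$, $\alpha\in(0,\frac12)^2$, if $a=a(k)$ grows fast enough.*

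**Theorem 2.** *As $\kappa\to\infty$, $\Xi_\kappa$ converges in law to $\mathrm{Sine}_1$, the bulk process of the GOE with density $1/\pi$.*

A diagonal argument then gives one-disc Sinai billiards with $R\to0$ and $kR\to\infty$ whose local statistics are GOE, without any hypothesis. The orthogonal class appears because inversion combined with complex conjugation is a symmetry.

The proof uses the mean value property of Cauchy disorder [14, 15], and a resolvent flow of the kind developed for band matrices and Anderson models (see [10] and the references there). The shadow of the disc is controlled in the spirit of large-scale regularity in homogenization [16]. The limit is identified by the loop equations of Bourgade and Huang [17]. A passage from stationarity to these equations also appears in [18].

Section 2 proves Theorem 1. In section 3 we split the Green function into a shadow part and a reflected part, and estimate both. Section 4 shows that the eigenfunctions have Gaussian moments and deduces Theorem 2.

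## 2 The KKR determinant at fixed $kR$

### 2.1 The Poisson model

Let $(x_j,\theta_j)$ be the Poisson process in (P). For $|l|,|l'|\le L$ put

$$G_{ll'}(z)=\sum_j\frac{e^{i(l'-l)\theta_j}}{x_j-z},\qquad C=\mathrm{diag}\Big(-\frac{Y_l(\kappa)}{J_l(\kappa)}\Big),$$

with symmetric summation. Let $\Xi_{\kappa,L}$ be the zeros of $\det(C+G(z))$. The case $L=0$ is the equation studied in [3].

The counting function of $\Xi_{\kappa,L}$ is that of the $x_j$ minus $n_-(C+G(x))$, where $n_-$ counts negative eigenvalues. For bounded holomorphic $h$ on the matrices with positive imaginary part, and $\mathrm{Im}\,z>0$,

$$\mathbb E\,h(G(z))=h(i). \tag{1}$$

The proof is recalled in section 3.1. Applied to $\mathrm{Im}\log\det$, it gives $\mathbb E\,n_-=\pi^{-1}\sum_l\arg(C_l+i)$.

Since $n_-$ increases with $L$, the counting functions converge, and their limit defines $\Xi_\kappa$. The expected truncation error at any point is

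$$\pi^{-1}\sum_{|l|>L}\arg(C_l+i). \tag{2}$$

### 2.2 From the billiard to the determinant

Restrict the quadratic form of the torus Laplacian to functions whose trace on the circle has no Fourier components $|l|\le L$. The resulting counting functions $N_L$ decrease to that of the Dirichlet problem. The interior of the disc has no level in our window, because $\kappa$ is not a Bessel zero.

By the Weinstein–Aronszajn formula, $N_L=N_{\rm free}-n_-(\mathcal S_L)$, where

$$\mathcal S_{ll'}(E')=\frac1{\mathcal A}\sum_j\frac{J_l(R\sqrt{E_j})J_{l'}(R\sqrt{E_j})\,e^{i(l'-l)\theta_j}}{E_j-E'}.$$

For $k^{5/4}\le\mathrm{Im}\,E'\le k^{3/2}$ above the window, the method of images gives

$$\mathcal S(E')=\mathrm{diag}\big(\tfrac i4J_lH^{(1)}_l(R\sqrt{E'})\big)+\text{images}. \tag{3}$$

The images form a smooth kernel on the circle, whose derivatives are all smaller than any power of $1/k$.

For $L'>L$, the function $N_L-N_{L'}\ge0$ is the boundary value of $\pi^{-1}\mathrm{Im}\log(\det\mathcal S_{L'}/\det\mathcal S_L)$. Its mean over the window is at most a constant times the value of this harmonic function at $k^2+ik^{3/2}$. We have $\arg(iJ_lH^{(1)}_l)=O(l^{-2})$ near $\kappa$. So by (3) the mean is at most a constant times (2), plus $o(1)$, uniformly in $L'$. It suffices to treat fixed $L$.

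Put $J=\mathrm{diag}\,J_l(\kappa)$ and $G_k(z)=4J^{-1}\mathcal S_L(E+4z/\mathcal A)J^{-1}-C$. The average over $E$ of $h(G_k(z))$ changes by $o(1)$ if the argument of $\mathcal S_L$ is raised to the height $k^{5/4}$. Hence, by (3), the $G_k$ satisfy (1) asymptotically, and are tight as Herglotz functions.

By (P), every limit has the form $G(z)+B_0+zB_1$, with $B_0$ Hermitian and $B_1\ge0$. Now $G(iy)\to i$ as $y\to\infty$, so (1) with $h(A)=\exp(iv^*Av)$ for all $v$ forces $B_1=B_0=0$. Thus $\mathrm{Im}\log\det(C+G_k)$ converges jointly with the free levels. This gives the first part of Theorem 1.

### 2.3 Long tori

Put $p_n=2\pi(n+\alpha_2)$ and $q_n(E)=(E-p_n^2)^{1/2}$. Each open transverse mode $n$ carries two families of levels, given by $\pm aq_n/2\pi-\alpha_1\in\mathbb Z$.

The numbers $p_n^2$ are distinct, so the $q_n$ and the constant function are linearly independent. As $a\to\infty$ at fixed $k$, Weyl's criterion shows that the phases $aq_n(E)$ become independent and uniform.

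In the variable $x$, each family then becomes a progression of step $\pi q_n$, with direction $(\pm q_n,p_n)$. The two families of one mode are offset by a fixed nonzero fraction of the step. For all but a fraction $o(1)$ of the window, every open mode has $q_n\ge k^{1/4}$.

As $k\to\infty$ we therefore superpose independent processes, each of which has at most one point in a given bounded set, with small probability. The limit is Poisson, with intensity $dx\,dp/(2\pi^2q)=dx\,d\theta/2\pi^2$. This completes the proof of Theorem 1.

## 3 Shadow and reflection

### 3.1 Green functions

From now on $L=\lfloor\kappa+\sqrt\kappa\rfloor$ and $M=2L+1$. Debye's asymptotics show that (2) tends to zero, so we need only study $\Xi_{\kappa,L}$.

The scattering matrix of the disc is $S=(C-i)/(C+i)$, with entries $-H_l^{(2)}/H_l^{(1)}$. For $0\le l\le\kappa-\sqrt\kappa$, Debye's formula gives $S_l$ with error $O(\kappa^{1/2}(\kappa-l)^{-3/2})$, and its phase has second derivative of size $(\kappa(\kappa-l))^{-1/2}$. Van der Corput's bound on dyadic ranges of $\kappa-l$ yields

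$$\sup_\theta\Big|\sum_{|l|\le L}S_le^{il\theta}\Big|\lesssim\sqrt M. \tag{4}$$

**Coordinates.** Write $c=M\theta/2\pi\in\mathbb R/M\mathbb Z$ and $\langle c\rangle=1+|c|$. Identify $\mathbb C^M$ with the trigonometric polynomials in $c$ of degree at most $L$, and put $a^Tb=\int ab\,dc$.

The reproducing vectors $e_c$, defined by $a(c)=e_c^Ta$, are real unit vectors with $\int e_ce_c^T\,dc=1$. For integer $b$ the $e_b$ form an orthonormal basis, to which $\|\cdot\|_1$ refers. We use freely that point values of polynomials of degree $O(M)$ are bounded by local averages with rapidly decaying weights.

Put $u_j=x_j/M$, and give each point, or *site*, an independent uniform time $t_j\in[0,1]$. The sites $(u_j,c_j,t_j)$ have intensity $du\,dc\,dt/\pi$. With $\gamma=1-t$, define

$$G_t(z)=\sum_{t_j\le t}\frac{e_{c_j}e_{c_j}^T}{u_j-z/M},\qquad T_t(z)=-(C+G_t(z)+i\gamma)^{-1}.$$

The function $u\mapsto h(A+e_ce_c^T/(u-z/M))-h(A)$ is holomorphic in the lower half-plane. Closing the contour shows that the compensator of the jumps cancels the drift of $i\gamma$. So every holomorphic function of $G_t+i\gamma$ is a local martingale, which proves (1). The same holds if only the sites in a given set of directions are revealed.

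In the rest of section 3 we take $z=0$. Put

$$W=(G_t+i\gamma+i)^{-1},\qquad U=1-2iW,\qquad \Sigma=(S^{-1}-U)^{-1}.$$

These matrices are symmetric, $\Sigma_0=S$, and

$$T=-W+2iW\Sigma W,\qquad 4\gamma\,\Sigma WW^*\Sigma^*=1+\Sigma U+(\Sigma U)^*. \tag{5}$$

The second identity follows from $1-UU^*=4\gamma WW^*$. The matrix $W$ belongs to a perfectly absorbing disc and describes the shadow, while $\Sigma$ describes the reflected wave.

Write $w_c=We_c$, $\hat w_c=w_c/\|w_c\|$, $w(c,c')=w_c(c')$ and $\tau_c=e_c^TTe_c$. A new site $(u,c)$ causes the jumps

$$\Delta W=-\frac{w_cw_c^T}{u+w(c,c)},\qquad \Delta\Sigma=\zeta\,(\Sigma\hat w_c)(\Sigma\hat w_c)^T,\qquad \zeta=\frac{2i\|w_c\|^2}{u-\tau_c}. \tag{6}$$

Here $-\mathrm{Im}\,w(c,c)\ge\|w_c\|^2$.

**Conventions.** We write $A\prec B$ if, for all $\varepsilon,D>0$, the bound $A\le M^\varepsilon B$ holds with probability at least $1-M^{-D}$, uniformly in the parameters. Processes are stopped when such a bound first fails. The symbol $\Lambda$ denotes a fixed power of $\log M$.

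We use the matrix Freedman inequality [19]. A martingale of $M\times M$ matrices, with jumps at most $b$ and both predictable quadratic variations at most $v$ in norm, is $\prec\sqrt v+b$. We also use the Mecke formula and the Poincaré inequality for Poisson processes [20].

### 3.2 The shadow

The aim of this subsection is the estimate

$$|\hat w_c(b)|\prec\langle b-c\rangle^{-1},\qquad 0\le t\le1. \tag{7}$$

We have $p^TW^{-1}q=\int pq\,\xi$, where

$$\xi=\sum_{t_j\le t}u_j^{-1}\delta_{c_j}+i(2-t)\,dc.$$

For a set $A$ of directions, $\xi^A$ and $W^A$ are obtained by replacing $\xi$ with $2i\,dc$ outside $A$. Steps (a), (b) and (d) apply to these as well.

Let $N$ be a large constant. With probability at least $1-M^{-D}$, no site has $|u|<M^{-N}$, and each interval of length $\lambda\ge1$ contains $O(V\lambda+\log^2M)$ sites with $|u|\le V$, for all $V$. Sites with $|u|>M^N$ contribute a matrix of norm at most $M^{-N/3}$, and we discard them in the estimates below.

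**(a) A Christoffel–Darboux formula.** Put

$$\epsilon_\pm(c)=e^{\pm2\pi iLc/M},\qquad h_\pm=e^{\pm i\pi c/M}\,W\epsilon_\pm,\qquad \mathbf h=(h_+,h_-),\qquad w_*=M^{-1}\epsilon_+^*W\epsilon_+ .$$

The Gohberg–Semencul formula [21] reads

$$2iMw_*\sin\frac{\pi(c-c')}M\;w(c,c')=\det(\mathbf h(c),\mathbf h(c')). \tag{8}$$

Indeed, as functions of $c$, both sides have degree $L+\frac12$ and the same two extreme coefficients. Both are orthogonal, with respect to $\xi$, to all functions of degree $L-\frac12$ with half-integer frequencies. Testing the difference against its conjugate and taking imaginary parts shows that it vanishes.

**(b) Local comparison.** Every interval of length $\log^8M$ contains a subinterval of length $\gtrsim\log^6M$ without sites with $|u|\le\log^{-6}M$. At its centre $b_0$, choose a polynomial $p$ with $p(b_0)=1$ and $|p(c)|\lesssim\exp(-|c-b_0|^{1/2})$.

Then $\|W^{-1}p\|\le\Lambda$, and $1=p^TW^{-1}w_{b_0}$ gives $\|w_{b_0}\|\ge1/\Lambda$. Since $w$ is Lipschitz, $|w(b,b')|\ge1/\Lambda$ for $b,b'$ within $1/\Lambda$ of $b_0$. In particular $M\prec\|W\|_{HS}^2$.

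For $c$ in the original interval, take such $b,b'$ with $|b-b'|\ge1/\Lambda$. By (8) and Cramer's rule, $\mathbf h(c)$ is a combination of $\mathbf h(b)$ and $\mathbf h(b')$ with coefficients at most $\Lambda\|w_c\|$. Put $\hat{\mathbf h}(c)=\mathbf h(c)/\|w_c\|$. Averaging over $b,b'$ gives, for $2\le q\le3$,

$$|\hat{\mathbf h}(c)|^q\le\Lambda\int_{|b-c|\le\Lambda}|\mathbf h(b)|^q\,db,\qquad \int|\hat w_c(c')|^2\,dc\le\Lambda. \tag{9}$$

For the second bound, insert the same combination in (8) when $|c-c'|\ge\Lambda$, and use $\|W\|\le1$.

**(c) One annulus.** Let $A=\{d\le|c|\le Kd\}$, with $d\ge M^\delta$, $K\le d^\beta$ and $Kd\le M/100$. The absolute constant $\beta$ is chosen below. Let $I_0=[-d,d]$, and let $I_1,I_2,\dots$ be the dyadic annuli outside it.

Call $A$ *regular* if, for $W^A$ and all $t$, we have $|w_*|\ge\frac14$ and the mean $N_i$ of $|\mathbf h|^2$ on each $I_i$ is bounded by a suitable absolute constant. This event depends only on the sites in $A$. We claim that it fails with probability at most $d^{-\beta/2}$.

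By (6), the jumps of $\mathbf h(c')$ are at most $|\hat w_c(c')||\hat{\mathbf h}(c)|$. Their second moments have density at most $|\hat w_c(c')|^2|\mathbf h(c)|^2\,dc$.

Let $q=2+\alpha$ and $Q=\int_{|c|\le2Kd}|\mathbf h|^q$. By Taylor's formula, the drift of $Q$ is at most a constant times

$$\int_Adc\int_{|c'|\le 2Kd}dc'\;|\mathbf h(c)|^2|\hat w_c(c')|^2\big(|\mathbf h(c')|^\alpha+|\hat{\mathbf h}(c)|^\alpha\big).$$

By (9), Hölder's inequality and $x^2y^\alpha\le\Lambda^\alpha x^q+\Lambda^{-2}y^q$, this is $O(\Lambda^\alpha Q)$.

Fix $\alpha>0$ so small that $\Lambda^\alpha\le(\log M)^{1/2}$, and put $\beta=\alpha/10$. Gronwall's and Doob's inequalities give $Q\le d^{1+2\beta}$ for all $t$, except with probability $M^{o(1)}d^{-\beta}$. Then (9) gives $\sup_A|\hat{\mathbf h}|^2\le d^{1-\beta}$.

Stop the process when this bound or regularity first fails. The martingale $w_*$ starts at $1/2i$ and has quadratic variation $O(d^{-\beta})$.

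The drift of $N_i$ is at most $|I_i|^{-1}\int_A|\mathbf h(c)|^2\int_{I_i}|\hat w_c|^2\,dc$. Points $c$ in $I_i$ or its two neighbours contribute $O(\max_jN_j)$. By (8), the other points contribute

$$O\Big(N_i\int_A\frac{|\mathbf h|^2|\hat{\mathbf h}|^2}{(d+|c|)^2}\,dc\Big)=O(d^{-\beta}).$$

The martingale part of $N_i$ also has quadratic variation $O(d^{-\beta})$. For the term linear in the jump, this follows from $\int|w_c^T(\bar h_\pm1_{I_i})|^2dc\le|I_i|N_i$. The quadratic term has jumps $O(d^{-\beta})$. Doob's and Gronwall's inequalities prove the claim.

**(d) Cutting a solution.** Let $\chi_d$ be a smooth cutoff, equal to $1$ on $|c|\le2d$ and to $0$ on $|c|\ge4d$, where $d\ge M^\delta$. Define

$$Q_d(p,q)=\int_{|c|\le5d}|p|\int_{|c|\ge d}\frac{|q|}{|c|}+\int_{|c|\le5d}|q|\int_{|c|\ge d}\frac{|p|}{|c|}.$$

Let $p$ be a polynomial of degree $L$, and let $q$ solve $\int p'q\,\xi=\int p'\sigma\,dc$ for all such polynomials $p'$. For $\chi=\chi_d$ or $1-\chi_d$ we claim

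$$\Big|\int\chi pq\,\xi-\int\chi p\sigma\,dc\Big|\prec Q_d(p,q)+Q_d(p,\sigma). \tag{10}$$

Errors smaller than any power of $1/M$ are omitted here.

Fix $\varepsilon\ll\delta$, and call a site *strong* if $|u|\le M^{-\varepsilon}$. Intervals of length $M^{\varepsilon/2}$ contain a bounded number of strong sites. Put $\omega=M^{-\varepsilon/4}$, and take a function $\phi$ with $\phi(0)=1$, frequencies in $[\omega,2\omega]$, and rapid decay on the scale $1/\omega$. The product

$$B(c)=\prod_{j\ \rm strong}\big(1-\phi(c-c_j)\big)$$

is bounded and vanishes at the strong sites. Only boundedly many factors matter at each point, so $B-1$ has frequencies in $[\omega,O(\omega)]$.

Let $g_\pm$ be the parts of $\chi p$ with $\pm l>L$. Their frequencies exceed the allowed band by at most $\omega$. Hence

$$\tilde p=\chi p-g_+\bar B-g_-B$$

has degree $L$ and equals $\chi p$ at the strong sites. The functions $g_\pm$ are commutators of $\chi$ with frequency projections, applied to $p$, so

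$$|g_\pm(c)|\lesssim\int\frac{|\chi(c)-\chi(c')|}{\langle c-c'\rangle}\,|p(c')|\,dc'.$$

The remaining part of $\xi$ has total variation at most $M^\varepsilon\Lambda$ on unit intervals. Testing the equation for $q$ with $\tilde p$ now gives (10).

**(e) Iteration over scales.** Let $f=W\epsilon_\pm$. Let $\rho(d)$ be one plus the largest root mean square of $f$ on the balls $|c|\le d'$ with $d'\ge d$. Define $\tilde\rho(d)$ in the same way with the annuli $d'\le|c|\le2d'$.

Take $p=\bar f$ and $q=f$ in (10), and then imaginary parts. This gives $\rho^2\prec\rho\tilde\rho$, that is,

$$\rho(d)\prec\tilde\rho(d). \tag{11}$$

Suppose that $A$ is regular. Let $a$ be a unit function in $L^2$, supported on an annulus of radius $d_1\in[10d,Kd/100]$. Let $\varphi$ solve the equation for $\xi^A$ with source $a$. By (8) and $\|\varphi\|\le1$, its root mean square at any scale $d'\ge d$ is $O(\sqrt{d_1}/\max(d_1,d'))$.

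The function $\chi=\chi_d+1-\chi_{Kd/4}$ equals one outside $A$ and vanishes on the support of $a$. Therefore

$$\int fa\,dc=\int\varphi\epsilon_\pm\,dc-\int\chi\varphi f\,\xi+\int\chi f\varphi\,\xi^A.$$

Apply (10) to the last two terms. The root mean square of $f$ on this annulus is then $\prec(d/d_1)\rho(d)+\rho(Kd)$.

Now take $d_1=M^\varepsilon d$ and use (11):

$$\rho(d)\le\sqrt{d_1/d}\;\rho(d_1)\prec\sqrt{d/d_1}\;\rho(d)+\sqrt{d_1/d}\;\rho(Kd).$$

The first term on the right can be absorbed, and $\varepsilon$ is arbitrary. Thus $\rho(d)\prec\rho(Kd)$ across a regular annulus. Across any annulus, $\rho(d)\le\sqrt K\rho(Kd)$.

Use the radii $M^\delta K^i$, with $K=M^{\delta/k_0}$ and a large constant $k_0$. There are boundedly many annuli, and their regularity events are independent. More than $k_0$ of them fail only with probability $O(M^{-\beta\delta k_0/2})$.

Since $\rho(M)\lesssim1$, we obtain $\rho(M^\delta)\prec M^{\delta/2}$. The centre and $\delta$ were arbitrary, so $|\mathbf h|\prec1$ everywhere, and $|\hat{\mathbf h}|\prec1$ by (9).

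The martingale $w_*$ now has jumps and quadratic variation $\prec1/M$, so it stays near $1/2i$. Formula (8) proves (7).

By (6) and (7), $w_c(b)$ has quadratic variation $\prec\langle b-c\rangle^{-2}dt$. Hence, conditionally on the past at time $t$,

$$\mathbb E\,\|w_c(t')-w_c(t)\|_1^2\prec t'-t. \tag{12}$$

### 3.3 The reflected wave

Call a unit vector $a$ *local* if $|a(b)|\prec\langle b-c\rangle^{-1}$ for some centre $c$. A *local family* is a measure on such vectors that gives mass $\prec1$ to each unit interval of centres. Operator norms of kernels refer to the $L^2$ spaces of local families.

Put $n=M\gamma$ and $\ell_t(a,a')=|a^T\Sigma_ta'|^2$. We first prove that, for every fixed $\delta_2>0$,

$$\ell_t(a,a')\prec1/n\qquad\text{for local }a,a'\text{ and }n\ge M^{\delta_2}. \tag{13}$$

At $t=0$ this follows from (4). Take $\delta\ll\delta_2$, and stop when an entry of $\Sigma$ exceeds $\Psi=M^\delta n^{-1/2}$.

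Until then, (5) gives $\mathrm{Im}\,\tau_c=\|w_c\|^2(1+\gamma+O_\prec(\Psi))$. So $|\zeta|\lesssim1$, and the second moments of the jumps define the local family

$$\mu_t(dc)=\frac{dc}\pi\int|\zeta|^2du=\frac{4\|w_c\|^2\,dc}{1+\gamma+O_\prec(\Psi)},$$

carried by the vectors $\hat w_c$. By (5) and (7),

$$\gamma(1+\gamma)\int\ell_t(a,\hat w_c)\,\mu_t(dc)=1+O_\prec(\Psi). \tag{14}$$

We write $A\mu B$ for the composition of two kernels with respect to $\mu$. Then

$$d\ell=\ell\mu_t\ell\,dt+dm,$$

where $m$ is a martingale.

**The martingale is small.** The jumps of $\Sigma$ have norm $\prec M\Psi^2$. By (5), its variance rate is $\prec M\Psi^2(1+\|\Sigma\|)/\gamma$. Freedman's inequality and stopping give $\|\Sigma\|\le M^{3\delta}/\gamma$.

Next expand local vectors in the $e_b$ around their centres. This bounds $\|m\|$, up to $\prec1$, by the largest norm of the martingale parts of the matrices

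$$\big(\Sigma_{b+j,\,b'+k}\;\overline{\Sigma_{b+j',\,b'+k'}}\big)_{b,b'}$$

over all fixed offsets $j,j',k,k'$. Their jumps are of two kinds.

- Terms linear in $\Delta\Sigma$ have the form $\zeta D_1\bar\Sigma D_2$, up to conjugation and permutations. The diagonal matrices $D_i$ contain the entries of $\Sigma\hat w_c$. These terms have norm $\prec\Psi^2\|\Sigma\|$, and by (14) their variance rate is $\prec\Psi^2\|\Sigma\|^2/\gamma$.
- The quadratic term has rank one and norm $\prec M\Psi^4$. By (14) and Schur's test, its variance rate is $\prec M^2\Psi^6/\gamma$.

Freedman's inequality on dyadic ranges of $\gamma$ gives

$$\|m_t\|\prec r_t/\gamma,\qquad r_t=M^{O(\delta)}n^{-1/2}. \tag{15}$$

**Stability.** Suppose that

$$\dot Z=(Z+\mathcal E)\mu_t\ell,\qquad Z_0=0,\qquad\|\mathcal E_t\|\prec r_t/\gamma .$$

Let $z_t$ be the supremum of $\|Z_t(\cdot,a')\|_{L^2}$ over local $a'$. By (14),

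$$\dot z\le(1+O_\prec(\Psi))\,z/\gamma+O_\prec(\|\mathcal E\|\sqrt M\,\Psi^2).$$

Integrating, and passing to the Hilbert–Schmidt norm, gives $\|Z_t\|\prec r_t/\gamma$, with a larger constant in $O(\delta)$.

**Closing the estimate.** Let $\ell^+$ solve $\dot\ell^+=\ell^+\mu_t\ell$ with $\ell^+_0=\ell_0$. By (4) and (14), $0\le\ell^+\prec1/n$. Stability, applied to $Z=\ell-\ell^+-m$, gives $\|\ell-\ell^+\|\prec r_t/\gamma$.

On $L^\infty$ the operator $(\ell-\ell^+)\mu_t$ has norm $\prec1/\gamma$. By interpolation, its norm on $L^p$ is $\prec r_t^{2/p}/\gamma$.

Let $\|\cdot\|_p$ denote the entrywise norm in the basis $e_b$. We conclude from this, (7) and Young's inequality that

$$\|\ell\mu_t\ell\|_p\prec\gamma^{-1}\big(M^{2/p}/n+r_t^{2/p}\|\ell\|_p\big).$$

The jumps of the entries of $\Sigma$ are $\prec\Psi^2\ll n^{-1/2}$. Taylor's formula and Young's inequality therefore bound the drift of $\|\ell\|_p^p$ by

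$$\gamma^{-1}\Big(\frac{\|\ell\|_p^p}{\log M}+M^{2+o(1)}n^{-p}\Big).$$

Hence $\mathbb E\|\ell_t\|_p^p\le M^{2+o(1)}n^{-p}$. By the maximal inequality, an entry exceeds $\Psi$ only with probability $M^{2-2\delta p+o(1)}$. Since $p$ and $\delta$ are arbitrary, (13) follows, and we may take $r_t=n^{-1/2}$.

**Mixing.** Let $t_0$ be the time at which $n=n_0=M^{1/10}$. We show that, with probability $1-o(1)$,

$$\big\|\gamma\ell_{t_0}-|\mu_{t_0}|^{-1}\big\|\le M^{-1/1000}, \tag{16}$$

where $|\mu|$ is the total mass.

Put $\nu_t=\int_0^t\mu_{t'}dt'$ and $F=\ell-\ell_0-\ell_0\nu_t\ell$. Then

$$dF=F\mu_t\ell\,dt+(1-\ell_0\nu_t)\,dm .$$

The integral of the last term is $(1-\ell_0\nu_t)m_t+\int_0^t\ell_0\mu_{t'}m_{t'}dt'$, which obeys (15). Stability gives $\|F\|\prec n^{-1/2}/\gamma$.

Work at $t_0$, and divide all $L^2$ norms by $\sqrt M$. For $f$ of norm one on a local family, put $h=\gamma\ell f$. Then $|h|\prec1$, and on every local family

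$$h=\ell_0\nu h+O_\prec(n_0^{-1/2})\quad\text{in }L^2. \tag{17}$$

By (14), the constant function $1$ also satisfies (17). Since $\ell_0$ is symmetric, it follows that

$$\frac1M\iint\ell_0(a,a')\,|h(a)-h(a')|^2\,\nu(da)\nu(da')\prec n_0^{-1/2}. \tag{18}$$

Restrict both integrals to times below $n_0^{-1/8}$. By (12), with probability $1-o(1)$ we may then replace $\hat w_c$ by $e_c$, at a cost $\prec n_0^{-1/32}$.

The kernel $\ell_0(e_c,e_{c'})$ is a probability density in $c-c'$, bounded by $O(1/M)$ because of (4). Its nonzero Fourier coefficients are therefore bounded away from one. So $h(e_c)$ is constant up to $O_\prec(n_0^{-1/64})$ in $L^2$.

Now restrict only the first integral in (18), and use $\int\ell_0(e_c,a')\,dc=1$. This shows that $h$ is equally close to the same constant on $\nu$. By (17) this holds on every local family. Finally (14) identifies the constant, which proves (16).

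## 4 Statistics of the energy levels

Fix exponents $0<\delta_2\ll\delta_1\ll1$. Let $t_1$ be the time at which $n=n_1=M^{\delta_2}$, and put $\gamma_i=1-t_i$.

Call a site *good* if $t_j\le t_0$ and $|u_j|\ge M^{-\delta_1}$. For good sites define

$$a_j=\hat w_{c_j}(t_0),\qquad \sigma^0_j=\frac{\|w_{c_j}(t_0)\|^2}{Mu_j^2},\qquad Z=\sum_{\rm good}\sigma^0_j .$$

Let $\mathbb A$ be the average over good sites with weights $\sigma_j^0/Z$.

The quantity $(1+\gamma)\|w_{c_j}\|^2/u_j^2$ equals $\mathrm{Im}\,(u_j+w^{(j)}(c_j,c_j))^{-1}$, where $w^{(j)}$ omits site $j$. By the Mecke formula and the martingale property, its mean is $\mathrm{Im}\,(u_j-i/2)^{-1}$. Hence $\mathbb EZ\to1$.

Also $Z=M^{-1}\mathrm{tr}(W^*WG')$, where $G'=\sum_{\rm good}e_{c_j}e_{c_j}^T/u_j^2$ has norm $\prec M^{2\delta_1}$. The Poincaré inequality and (6) give $\mathrm{Var}\,Z\prec M^{4\delta_1-1}$. So $Z\to1$ in probability, and $\mathbb A$ gives mass $\prec M^{2\delta_1-1}$ to unit intervals.

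### 4.1 Gaussian amplitudes

We condition on the past at $t_0$, on the event where (16) holds and $Z\ge\frac12$. We also freeze the vectors $\hat w_c$ at time $t_0$.

Let $\bar\mu$ be the probability measure proportional to $\|w_c(t_0)\|^2dc$. In this subsection we put $n=4\gamma\|W_{t_0}\|_{HS}^2$, which changes $n$ only by a factor $M^{o(1)}$. Define

$$g_c(j)=\sqrt n\;a_j^T\Sigma_t\hat w_c,\qquad \Gamma_{dc}=\sqrt n\;\hat w_d^T\Sigma_t\hat w_c .$$

Both are $\prec1$. By (12), freezing causes errors $O(M^{-1/3})$ in all the averages below. We call such errors negligible.

Use the time $\vartheta=-\log\gamma$. Then $g_c$ has drift $-g_c/2$ and jumps $\zeta n^{-1/2}g_d\Gamma_{dc}$. The second moments of $\zeta$ have density $(1+O_\prec(n^{-1/2}))\,n\bar\mu(dd)\,d\vartheta$, and $\int\zeta^2du=0$.

We have $U\bar w_c=w_c+2i\gamma W^*w_c$. So (5) gives, up to negligible terms,

$$\int|\Gamma_{dc}|^2\bar\mu(dc)=1+O_\prec(n^{-1/2}),\qquad \int\Gamma_{dc}\,\bar g_c\,\bar\mu(dc)=n^{-1/2}(g_d+\bar g_d). \tag{19}$$

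In the same way, $\int g_c(j)\bar g_c(j')\,\bar\mu(dc)\prec n^{-1/2}+|a_j^T\bar a_{j'}|$.

Consider $2m\le8$ *slots*, each holding a function $g_{c_i}$ (sign $+$) or $\bar g_{c_i}$ (sign $-$). Let $\mathsf D$ be the $\mathbb A$-average of their product minus the Wick sum, that is, the sum over pairings of the products of pair averages. It is linear in each slot.

For a partition $\pi$ of the slots, give all slots in a block the same $c$, and integrate the blocks independently over $\bar\mu$. Let $\Phi_\pi$ be the expectation of the resulting mean of $|\mathsf D|^2$. Let $\Phi$ be the maximum over all partitions and signs. We prove

$$\Phi(t_1)\le M^{-1/2000}. \tag{20}$$

Write $\mathsf D^i$ or $\mathsf D^{ik}$ when the indicated slots are moved to $d$. The drift of $|\mathsf D|^2$ is

$$-2m|\mathsf D|^2+\int\bar\mu(dd)\Big[\Big|\sum_{i\in+}\Gamma_{dc_i}\mathsf D^i\Big|^2+\Big|\sum_{i\in-}\bar\Gamma_{dc_i}\mathsf D^i\Big|^2+2\,\mathrm{Re}\sum_{i\in+,\,k\in-}\bar{\mathsf D}\,\Gamma_{dc_i}\bar\Gamma_{dc_k}\mathsf D^{ik}\Big].$$

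Higher powers of the jumps add $O_\prec(n^{-1/2}\Phi)$ after averaging. The terms in the bracket are of four kinds.

1. The diagonal term of a singleton block contributes $\Phi_\pi$, by the first identity in (19).
2. If $\{i,k\}$ is a block with opposite signs, its term in the last sum is at most $2\Phi_\pi$, by Schur's test.
3. Any other term in which $i$ or $k$ is a singleton is $O_\prec(n^{-1/2}\Phi)$. The variable of that singleton occurs only in one factor $\Gamma$ and in one slot of the opposite sign, so the second identity in (19) applies.
4. Every remaining term moves slots out of larger blocks. It is $\prec\Phi_{\pi'}+(\Phi_\pi\Phi_{\pi'})^{1/2}$ for partitions $\pi'$ with more blocks.

Let $q_\pi$ be the number of slots in singletons or in pairs of opposite sign. We have shown that

$$\frac{d\Phi_\pi}{d\vartheta}\le\Big(q_\pi-2m+\frac1{\log M}\Big)\Phi_\pi+M^{o(1)}\Big(\sum_{\pi'}\Phi_{\pi'}+n^{-1/2}\Phi\Big)+O(M^{-1/3}). \tag{21}$$

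Call $\pi$ *neutral* if $q_\pi=2m$. The partitions $\pi'$ arising from a neutral one are neutral. All other partitions are damped at a rate at least one.

Initially every $\Phi_\pi$ is $\prec1$, and the neutral ones are small. To see this, expand $|\mathsf D|^2$ using independent copies of $j$.

- If $\pi$ has a singleton, integrating over it produces $\int g_c(j)\bar g_c(j')\bar\mu(dc)$, whose mean modulus is $\prec n_0^{-1/2}$.
- If $\pi$ consists of pairs, the same argument disposes of every Wick term that links different blocks. What remains is $\mathbb A\prod_i|g_{c_i}|^2-\prod_i\mathbb A|g_{c_i}|^2$.

The mean square of this difference is a signed sum of products of the quantities $\int|g_c(j)|^2|g_c(j')|^2\bar\mu(dc)$, and it vanishes if they all equal one. By (13) and (16), they differ from one by $O_\prec(M^{\delta_1-1/1000})$ in the mean.

Integrate (21), starting from the partitions with most blocks. This gives

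$$\Phi(\vartheta)\prec\frac n{n_0}+M^{\delta_1-1/1000}+\int^\vartheta n^{-1/2}\Phi\,d\vartheta' .$$

Since $\int n^{-1/2}d\vartheta\prec n_1^{-1/2}$, the integral can be absorbed, and (20) follows.

### 4.2 The eigenfunctions

Let $X=\mathrm{diag}(x_j)$, and let $V$ have columns $v_j=\sqrt Me_{c_j}$. Write

$$\begin{pmatrix}X-z&V^T\\V&-C\end{pmatrix}^{-1}=\begin{pmatrix}\mathcal R&P\\P^T&T\end{pmatrix},\qquad P=-(X-z)^{-1}V^TT .$$

By Krein's formula, $\mathcal R$ is the resolvent of a real self-adjoint operator $H$ on the sites, with spectrum $\Xi_{\kappa,L}$. We denote its eigenvalues by $\lambda_i$. We have $\mathrm{Im}\,T=\mathrm{Im}\,z\;P^*P$. At time $t$ the same definitions apply to the revealed sites, with $C+i\gamma$ in place of $C$.

Put $s(z)=\sum_i(\lambda_i-z)^{-1}$, summed symmetrically. It is stationary and tends to $i$ at $i\infty$. It therefore has the mean value property $\mathbb Eh(s(z))=h(i)$, as in [15].

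Set

$$\eta=n_1^{2/3},\qquad y_j=\sqrt\eta\,\mathcal R(i\eta)\mathbf 1_j,\qquad \sigma_j=\|y_j\|^2=\mathrm{Im}\,\mathcal R_{jj}(i\eta).$$

By (1) and (4), the conditional mean of $\sigma_j$ given the site $j$ is

$$\mathrm{Im}\,\big(M(u_j-\bar\tau)-i\eta\big)^{-1}\lesssim\frac1{M(1+u_j^2)},\qquad\bar\tau=\tfrac i2+o(1). \tag{22}$$

In particular, the sites that are not good have total weight $O(M^{-\delta_1})$ in the mean. The estimates in this subsection hold with probability $1-o(1)$.

**Removing the absorption.** For a good site $j$, the corresponding column of the inverse at time $t_1$ and $z=0$ is $(\psi,f)$, where

$$f=-T_{t_1}v_j/x_j,\qquad \psi=X^{-1}(\mathbf 1_j-V^Tf).$$

Call the sites with times after $t_1$ *late*. The resolvent identity gives

$$y_j=\sqrt\eta\,\big[(1+i\eta\mathcal R)\psi-\mathcal RV_{\rm late}^Tf-i\gamma_1Pf\big],$$

with $\mathcal R$ and $P$ evaluated at $i\eta$.

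Remove from $\psi$ the term $\mathbf 1_j/x_j$ and the components with $|u|<M^{-\delta_1}$. What remains of $y_j$ is $\mathcal Kf$, for a linear map $\mathcal K$ that does not depend on $j$. We claim

$$\|\mathcal Kf\|^2\le n_1^3M^{3\delta_1}\Big(\frac{\|f\|^2}M+\sum_{{\rm late},\ |u_k|\le M^{10}}\frac{|f(c_k)|^2}{1+|u_k|}\Big). \tag{23}$$

There are four contributions.

- For the first term of $y_j$, use $\|1+i\eta\mathcal R\|\le2$ and $\|\sum e_{c_k}e_{c_k}^T/u_k^2\|\prec M^{2\delta_1}$, summed over $|u_k|\ge M^{-\delta_1}$.
- For the late sites with $|u_k|\le M^{10}$, use Cauchy–Schwarz. By (22), $\sum M(1+|u_k|)\sigma_k$ over these sites has mean $O(n_1\log M)$.
- The other late sites contribute $O(M^{-3}\|f\|)$, by the formula $\mathcal R=(1-PV)(X-z)^{-1}$.
- For the last term, $\eta\|P\|^2\le\mathrm{tr}\,\mathrm{Im}\,T$, which has mean at most $M$.

By (5), $f=(w_{c_j}-2iW\Sigma w_{c_j})/(\sqrt Mu_j)$. Define

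$$\varphi_j=-2i\,\mathrm{sign}(u_j)\,\mathcal KW_{t_1}\Sigma_{t_1}a_j .$$

Then

$$\sum_{\rm good}\big\|y_j-\sqrt{\sigma_j^0}\,\varphi_j\big\|^2\le M^{-\delta_1/2}. \tag{24}$$

To check this, sum each discarded term over $j$.

- The terms $\mathbf 1_j/x_j$ give $O_\prec(\eta M^{\delta_1-1})$.
- The shadow part $w_{c_j}$ of $f$ gives $n_1^{O(1)}M^{O(\delta_1)-1}$ in $\mathcal Kf$. This follows from (23), because the late sites are independent of it.
- In the components $k$ with $|u_k|<M^{-\delta_1}$, the shadow part gives $O_\prec(\eta M^{2\delta_1-1})$, by the symmetry of $w(c_j,c_k)$.
- In the same components the reflected part gives at most $\eta\sum_k\|w_{c_k}\|^2/(Mu_k^2)$, by (13). This has mean $O(\eta M^{-\delta_1})$.
- Replacing $w_{c_j}(t_1)$ by $w_{c_j}(t_0)$ is negligible, by (12).

Up to freezing, $(W\Sigma a_j)(c)=n^{-1/2}\|w_c\|g_c(j)$. Consider the moment tensors of $\varphi_j$ and $\bar\varphi_j$ under $\mathbb A$, of even order at most eight. Apply (23) in each slot and average over the late sites. Coinciding late sites produce exactly the partitions of section 4.1. By (20), these tensors therefore differ from their Wick sums by at most $M^{-1/10^4}$ in Hilbert–Schmidt norm.

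Their covariances follow from (24) and the exact relations

$$\sum_jy_jy_j^*=\frac\eta{H^2+\eta^2},\qquad\sum_jy_jy_j^T=\frac\eta{(H-i\eta)^2}. \tag{25}$$

The error in trace norm is $O(M^{-\delta_1/5})$, which is smaller than any power of $1/\eta$ that we need.

**The density.** Next we show that

$$s(i\eta)\to i\quad\text{in probability}. \tag{26}$$

Let $m_t(z)=\sum_{\rm good}\mathcal R_{t,jj}(z)$. For $t\ge t_0$ the process $m_t(i\eta)$ is a martingale. A new site $(x,v)$ changes it by at most

$$\frac{\mathrm{Im}\,v^TTv}{\eta\,|x-i\eta-v^TTv|}.$$

Its variance accumulated after $t_1$ is thus $O(n_1/\eta^2)=o(1)$.

At time $t_1$, the resolvent identity gives

$$|m_{t_1}(i\eta)-m_{t_1}(0)|\le2\eta\sum_{\rm good}\|\psi\|^2 .$$

By (13) and the shadow estimates above, the right side is at most $M^{o(1)}\eta/n_1=o(1)$.

Finally $\mathrm{Im}\,m_{t_1}(0)=Z+o(1)$, by (5), (12) and (13). Hence $\mathrm{Im}\,s(i\eta)\to1$. The mean value property with $h(s)=e^{i\omega s}$, $\omega>0$, then forces $\mathrm{Re}\,s(i\eta)\to0$.

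**Diagonal Green functions.** For nonreal $w$ put

$$\hat g_j(w)=\frac{\mathcal R_{jj}(w)-\mathrm{Re}\,\mathcal R_{jj}(i\eta)}{\sigma_j}=\frac w\eta+\frac{y_j^*h_w(H)y_j}{\sigma_j},\qquad h_w(\lambda)=\frac{w^2+\eta^2}{\eta(\lambda-w)}.$$

Let $Q_h(j)=\varphi_j^*h(H)\varphi_j$. The operator $h_w(H)$ is Hilbert–Schmidt, with norm of order $\eta$. So Wick's rule applies to products of up to four such forms.

Take also $h(\lambda)=\eta^4/(\lambda^2+\eta^4)$. Then $\sum_j(\sigma_j-y_j^*h(H)y_j)$ is nonnegative and has mean $O(1/\eta)$. By Wick's rule and (25), $Q_h$ has $\mathbb A$-mean $1+o(1)$ and variance $o(1)$. Therefore $\sum_{\rm good}|\sigma_j-\sigma_j^0|\to0$, and $\hat g_j(w)-Q_{h_w}(j)\to0$ in $\mathbb A$-probability.

Write $s[w,w']=(s(w)-s(w'))/(w-w')$. Wick's rule, (25) and (26) give

$$\mathbb A\,Q_{h_w}Q_{h_{w'}}=s(w)s(w')+2s[w,w']+o(1),\qquad \mathbb A|Q_{h_w}|^4\lesssim1+|s(w)|^4. \tag{27}$$

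The same argument applies to derivatives in $w$ and $w'$.

### 4.3 Level statistics

We use the following theorem of Bourgade and Huang [17], in the case $\beta=1$. Let $s$ be a random Herglotz function whose representing measure is a locally finite counting measure, and whose values have all moments. Extend it by $s(\bar w)=\overline{s(w)}$. Suppose that, for every monomial $F$ in values $s(w_k)$ at nonreal points, and every nonreal $w$,

$$\mathbb E\Big[\big(1+s(w)^2+s'(w)\big)F+2\sum_k\partial_{w_k}s[w,w_k]\;\partial_kF\Big]=0. \tag{28}$$

Then the poles of $s$ form the $\mathrm{Sine}_1$ process of density $1/\pi$.

Our functions $s$ are tight, by the mean value property. We verify (28) for every limit as $\kappa\to\infty$.

First let $F$ be a smooth, compactly supported function of finitely many values of $s$, including $s(w)$. Conjugate values are treated as values at conjugate points.

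The identity $\partial_{x_j}\mathcal R_{jj}=-\mathcal R_{jj}^2$ gives

$$\partial_{x_j}\hat g_j=-\sigma_j(1+\hat g_j^2),\qquad\partial_{x_j}s(w_k)=-\sigma_j\hat g_j'(w_k).$$

Let $\phi_K$ be a smooth, compactly supported cutoff of the identity map on $\mathbb C$ at radius $K$. The product $\phi_K(\hat g_j(w))F$ has the same limit as $x_j\to+\infty$ and as $x_j\to-\infty$. The Poisson intensity is constant in $x_j$, so the Mecke formula yields

$$\mathbb E\sum_j\partial_{x_j}\big[\phi_K(\hat g_j(w))\,F\big]=0 .$$

By Harnack's inequality, the sum is bounded by a $K$-dependent constant times $\mathrm{Im}\,s(i\eta)$. This variable has mean one and tends to one, so it is uniformly integrable.

We may therefore let $\kappa\to\infty$, replacing $\hat g_j$ by the quadratic forms of section 4.2. The fourth moment bound in (27) then lets us take $K\to\infty$. Every limit satisfies

$$\mathbb E\Big[(1+s(w)^2+2s'(w))F+\sum_k\big(s(w)s'(w_k)+2\partial_{w_k}s[w,w_k]\big)\partial_kF\Big]=0 .$$

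Stationarity in the energy, applied to $s(w)F$, gives

$$\mathbb E\Big[s'(w)F+s(w)\sum_ks'(w_k)\,\partial_kF\Big]=0 .$$

The difference of these two equations is (28) for compactly supported $F$.

It remains to obtain the moments. Write $s=s(w)$ and take

$$F=\bar s^2|s|^{2q-4}(1+\varepsilon|s|^2)^{-q-1},\qquad q\ge2,$$

which is admissible by approximation. The derivatives and divided differences in (28) are $O(|s|)$, because $s$ is Herglotz. So the expectation of $|s|^{2q}(1+\varepsilon|s|^2)^{-q-1}$ is bounded by a constant times the same expectation with the powers $2q-1$ and $2q-2$. It is therefore bounded uniformly in $\varepsilon$.

All moments are finite, and dominated convergence extends (28) to monomials. Every limit of $\Xi_{\kappa,L}$ is thus $\mathrm{Sine}_1$. Since (2) tends to zero, Theorem 2 is proved.

## 5 Concluding remarks

The diffractive determinant of [3] is the first member of a family indexed by $kR$, whose zeros acquire exactly the GOE statistics as $kR$ grows. No trace formula was needed. The only randomness is the apparent randomness of the empty spectrum.

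The disc entered Theorem 2 through the tail (2) and the exponential sum (4), which says that the reflected wave is spread over all directions. The same proof applies to any radial scatterer with these two properties.

Three limitations remain. For a fixed torus the result depends on (P). We take $k\to\infty$ before $kR\to\infty$, so a disc of fixed radius is not covered. Finally, the symmetric Bloch phases that describe the Dirichlet square of [3] violate (P), and would require a separate treatment of each symmetry class.

## References

1. O. Bohigas, M.-J. Giannoni and C. Schmit, Phys. Rev. Lett. **52**, 1 (1984).
2. M. V. Berry, Ann. Phys. **131**, 163 (1981).
3. P. Dahlqvist and G. Vattay, *Periodic orbit quantization of the Sinai billiard in the small scatterer limit*, arXiv:chao-dyn/9710012.
4. P. Šeba, Phys. Rev. Lett. **64**, 1855 (1990).
5. E. Bogomolny, U. Gerland and C. Schmit, *Singular statistics*, arXiv:nlin/0012003.
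6. Z. Rudnick and H. Ueberschär, Commun. Math. Phys. **316**, 763 (2012).
7. C. Lutsko, *Spacing statistics for a point scatterer on the cubic three-torus*, arXiv:2610.10031.
8. J. Moy, *Smooth spectral statistics of random perturbations of Schrödinger operators near Anosov energy levels*, arXiv:2610.09869.
9. B. Valkó and B. Virág, Trans. Amer. Math. Soc. **366**, 3709 (2014).
10. F. Yang and J. Yin, *Delocalization and bulk universality for finite-volume Anderson models at weak disorder*, arXiv:2612.36895.
11. M. V. Berry and M. Tabor, Proc. R. Soc. Lond. A **356**, 375 (1977).
12. J. Griffin and J. Marklof, *Quantum transport in a crystal with short-range interactions: the Boltzmann–Grad limit*, arXiv:2012.15312.
13. J. Marklof, Ann. of Math. **158**, 419 (2003).
14. P. Lloyd, J. Phys. C **2**, 1717 (1969).
15. M. Aizenman and S. Warzel, *On the ubiquity of the Cauchy distribution in spectral problems*, arXiv:1312.7769.
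16. M. Avellaneda and F.-H. Lin, Comm. Pure Appl. Math. **40**, 803 (1987).
17. P. Bourgade and J. Huang, *Loop equations characterize random matrix statistics*, arXiv:2607.07617.
18. Y. He, J. Huang and X. Wang, *Bulk universality of random regular graphs*, arXiv:2610.08127.
19. J. A. Tropp, arXiv:1101.3039; E. Bacry, S. Gaïffas and J.-F. Muzy, arXiv:1412.7705.
20. G. Last and M. Penrose, *Lectures on the Poisson Process* (Cambridge University Press, 2018).
21. I. Gohberg and A. Semencul, Mat. Issled. **7**, 201 (1972).
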